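\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\bt}{\mathbf t}
\newcommand{\btau}{\boldsymbol\tau}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{A prime number theorem for Hecke orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, unconditionally, that the points $(p+i)/N$ with $p<N$ prime become equidistributed in the modular surface as $N\to\infty$. The main step is a level of distribution $1/3$ for bilinear sums along horocycles, which also holds for every Diophantine orbit. It follows that the closure of every non-periodic horocycle orbit at prime times has volume at least $1/(1+\log 2)$.
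\end{abstract}

\maketitle

\section{Introduction}

Given a point of a dynamical system, one would like to know how its orbit is distributed when it is observed only at prime times. For rotations the answer is due to Vinogradov, and for nilsystems to Green and Tao \cite{GT}. The simplest unipotent flow for which it is not known is the horocycle flow on $X=\Gamma\backslash G$, where $G=SL(2,\R)$ and $\Gamma=SL(2,\Z)$. Put
\[
h(t)=\begin{bmatrix}1&t\\0&1\end{bmatrix},\qquad
a(y)=\begin{bmatrix}y^{1/2}&0\\0&y^{-1/2}\end{bmatrix},\qquad u=h(1),
\]
let $\mu_G$ be the invariant probability measure on $X$, and for $x\in X$ let
\[
P_x=\{xu^p:p\text{ prime}\},\qquad \pi_{x,N}=\frac1{\pi(N)}\sum_{p<N}\delta_{xu^p},
\]
where $\pi(N)$ counts the primes below $N$. Weak limits are taken on the one-point compactification of $X$. A point is \emph{generic} if its horocycle is not closed, and it is conjectured that $\pi_{x,N}\to\mu_G$ for such points.

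Sarnak and Ubis \cite{SU} showed that for generic $x$ every weak limit is at most $10\mu_G$. They also studied the \emph{Hecke orbit}, which starts at $H_N=\Gamma a(1/N)$ and whose prime points lie over $(p+i)/N$. Assuming the Ramanujan/Selberg conjectures, they placed the weak limits of $\pi_{H_N,N}$ between $\frac15\mu_G$ and $\frac95\mu_G$. Their paper also locates the obstacle to an asymptotic formula. The sieve of Duke, Friedlander and Iwaniec \cite{DFI} needs a level of distribution $1/2$ for linear sums and $1/3$ for bilinear sums. For the Hecke orbit they reach the first level, but for the second they obtain $3/19$, or $1/5$ conditionally.

Later work includes M\"obius disjointness \cite{BSZ}, extensions of the sieve results to other spaces \cite{Mc,St}, and the joint equidistribution of pairs of Hecke orbits \cite{BM,As}. The effective Ratner theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW} gives a small positive level for the bilinear sums of a general orbit, which Forni, Kanigowski and Radziwi\l\l\ \cite{FKR} used to treat products of two primes. Density of $P_x$ is proved in \cite{KR} under the Hardy--Littlewood conjecture.

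Our first result settles the problem for the Hecke orbit.

\begin{theorem}[Prime Hecke orbits equidistribute]\label{hecke}
We have $\pi_{H_N,N}\to\mu_G$ as $N\to\infty$. More generally, $\pi_{x_N,N}\to\mu_G$ for any points $x_N$ on closed horocycles of length $N^{1+o(1)}$.
\end{theorem}

This gives the asymptotic formula in the variant of the Linnik--Skubenko problem posed in \cite{SU}. Let $N$ be prime and let $M_N$ be the set of integer $2\times2$ matrices of determinant $N$. The \emph{slope} of $A\in M_N$ is the integer $0\le b<N$ with $A\in\Gamma\left[\begin{smallmatrix}1&b\\0&N\end{smallmatrix}\right]$, or $\infty$ if there is none.

\begin{corollary}\label{linnik}
Let $U\subset G$ be compact, of positive measure and with boundary of measure zero. As $N\to\infty$ through the primes,
\[
\frac{|\{A\in M_N:A/\sqrt N\in U,\ A\text{ has prime slope}\}|}{|\{A\in M_N:A/\sqrt N\in U\}|}\sim\frac1{\log N}.
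\]
\end{corollary}

Theorem \ref{hecke} rests on an estimate which does not need the horocycle to be closed. Let $\hgt(\Gamma g)=\max_{\gamma\in\Gamma}\operatorname{Im}(\gamma g\cdot i)$, and let $\cF$ be the set of real functions $f\in C_c^\infty(X)+\R$ with $|f|\le1$ and $\int f\,d\mu_G=0$.

\begin{theorem}[Level $1/3$ for bilinear sums]\label{bilinear}
Given $\epsilon>0$ and $f\in\cF$ there is $\delta>0$ with the following property. If $\hgt(xa(N))\le N^\delta$, $|\alpha_m|,|\beta_n|\le1$ and $N^\epsilon\le M\le N^{1/3-\epsilon}$, then
\[
\sum_{M\le m<2M}\ \sum_{n\le N/m}\alpha_m\beta_nf(xu^{mn})\ll_{\epsilon,f}N^{1-\delta}.
\]
If $\beta_n=1$ for all $n$, the lower bound on $M$ can be dropped.
\end{theorem}

Call $x=\Gamma g$ \emph{Diophantine} if $\hgt(xa(N))=N^{o(1)}$. This says that $g\cdot\infty$ has irrationality exponent $2$, as every real algebraic irrational does.

\begin{theorem}[Non-concentration at primes]\label{closure}
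If $x$ is Diophantine, every weak limit $\nu$ of $\pi_{x,N}$ satisfies
\[
d\nu\le(1+\log2)\,d\mu_G.
\]
If $x$ is any generic point, this holds for some weak limit, and therefore $\mu_G(\overline{P_x})\ge1/(1+\log2)>0.59$.
\end{theorem}

\emph{Remark:} We do not prove the conjecture for a fixed generic point. For Diophantine $x$, the argument of section \ref{sec-hecke} would give it from a level $1/2$ for the \emph{linear} sums. We have that level only for closed horocycles.

We now describe the method and the contents of the sections. Fix $m,n$ and consider the points $xu^{m(n+j)}$, $0\le j<H$. They form a sparse sample of a piece of horocycle of length about $T=MH$. There are about $T^3$ distinguishable pieces of this length and about $N$ pairs $(m,n)$. In section \ref{sec-products} we show that these pairs produce typical pieces as soon as $T^3$ is a little smaller than $N$. This is the source of the exponent $1/3$. If the bilinear sum is large, then many of the samples correlate with one of the $N/M$ translates of $\beta$. The next theorem says that so few sequences cannot predict a typical sample.

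\begin{theorem}[Sparse samples are unpredictable]\label{maximal}
Given $\epsilon>0$ and $f\in\cF$ there is $\delta>0$ such that the following holds for large $T$. Let $H\in[T^\epsilon,T]$ be a power of two, let $\cT=\{j/H:0\le j<H\}$, and let $\cB$ be a family of at most $T^{3-\epsilon}$ functions on $\cT$ bounded by $1$. Then
\[
\mu_G\Big\{z:\max_{b\in\cB}\big|\E_{\tau\in\cT}\,b(\tau)f(zh(\tau)a(1/T))\big|\ge T^{-\delta}\Big\}\le T^{-\delta}.
\]
\end{theorem}

Section \ref{sec-prelim} collects the tools. In section \ref{sec-sep} we show that boundedly many sample points, each known to a small power precision, essentially determine a typical $z$. The proof uses projection inequalities obtained from submodularity, in the spirit of B\'enard and He \cite{BH}. In section \ref{sec-pred} we show that weak correlation with a member of $\cB$ can be turned into such knowledge of the sample points at little cost. Here the mechanism is the shearing of nearby orbits, which goes back to Ratner \cite{Ra}. Section \ref{sec-products} applies cone decoupling \cite{BD} through a high--low argument, as in \cite{GGG,MO}. The plan of combining invariance under short shifts with non-concentration goes back to Venkatesh \cite{Ve}. The sieve arguments are in sections \ref{sec-closure} and \ref{sec-hecke}.

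\section{Approximation and counting}\label{sec-prelim}

We give $X$ the distance $d$ induced by a left invariant metric on $G$. The injectivity radius at $x$ is $\asymp1/\hgt(x)$, and $\mu_G\{\hgt>Y\}\ll1/Y$. We have $a(y)h(t)=h(yt)a(y)$. We identify an element $\xi$ of the Lie algebra $\mathfrak g$ with the polynomial $\xi(s)$ of degree at most two defined by
\begin{equation}\label{adjoint}
h(-s)\,\xi\,h(s)=\begin{bmatrix}\xi'(s)/2&\xi(s)\\-\xi''/2&-\xi'(s)/2\end{bmatrix}.
\end{equation}
Then $a(1/R)\xi a(R)$ is the polynomial $\xi(Rs)/R$.

\begin{lemma}[Interpolation]\label{interp}
Let $\rho$ be small, $t_0=0$, and $\rho^{1/100-j/4}\le|t_j|\ll\rho^{-j/4}$ for $1\le j\le100$. Suppose that $d(yh(t_j),y'h(t_j))\ll\rho$ and $\hgt(yh(t_j))\le\rho^{-1/100}$ for $0\le j\le 100$. Then $d(ya(\rho^{-25}),y'a(\rho^{-25}))\le\rho^{25}$.
\end{lemma}

\begin{proof}
Write $y'=y\exp\xi$ with $\xi=O(\rho)$. We show by induction that $\xi(t_j)\ll\rho$. Interpolate at $0,t_{j-2},t_{j-1}$, using the bound on the coefficients of $\xi$ in place of the missing nodes when $j\le2$. This gives $\xi(s)\ll\rho^{1/5}$ for $|s|\ll\rho^{-j/4}$. So $h(-t_j)\xi h(t_j)$ is smaller than the injectivity radius at $yh(t_j)$, and by hypothesis it is $O(\rho)$. A last interpolation gives $\xi(s)\ll\rho^{1/5}$ for $|s|\le\rho^{-25}$, which implies the claim.
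\end{proof}

We use \cite[Theorem 1.1]{LMW} in the following form. There are constants $A,c>0$ such that, if $Q$ exceeds a fixed power of $2+\hgt(z)+\hgt(z')$ and $K\ge Q^A$, one of two things happens. Either the curve $(zh(s)a(1/K),z'h(s)a(1/K))$, $0\le s\le1$, is equidistributed in $X\times X$ with error $Q^{-c}$ times a Sobolev norm, or $(z,z')$ is within $(Q\log K)^A/K$ of a closed orbit of the diagonal copy of $G$ of volume at most $Q$. These orbits are graphs of Hecke correspondences of degree $O(Q)$.

\begin{lemma}[Few orbits correlate with a given function]\label{few}
Let $f\in\cF$, $K,R\ge3$, and let $c:[0,1]\to[-1,1]$ be measurable. The points $z$ with $\hgt(z)\le R$ and
\[
\Big|\int_0^1c(s)f(zh(s)a(1/K))\,ds\Big|\ge1/R
\]
can be covered by $\ll_f(R\log K)^{O(1)}$ balls of radius $1/K$.
\end{lemma}

\begin{proof}
Choose a maximal set of such points for which the functions $f(zh(s)a(1/K))$ have pairwise inner products at most $1/(2R^2)$ in absolute value. By Cauchy's inequality it has $O(R^2)$ elements. Any other such point $z'$ has a larger inner product with a chosen point $z$. Apply the theorem above to $f\otimes f$, smoothly truncated at height $R^{O(1)}$, with $Q\asymp_f R^{O(1)}$. The truncation is harmless by quantitative non-divergence. The first alternative fails, and the second places $z'$ in one of $(Q\log K)^{O(1)}$ balls depending only on $z$. If $K<Q^A$ there is nothing to prove.
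\end{proof}

The next lemma is a form of the relation between large eigenvalues and non-expanding sets found by Arora, Barak and Steurer \cite{ABS}.

\begin{lemma}[Clusters]\label{cluster}
Let $\mathcal E$ be a bipartite multigraph with $T^{O(1)}$ edges, where $T\to\infty$. Suppose that each vertex $v$ carries a vector $w_v$ in the unit ball of a real Hilbert space, and that $\langle w_v,w_{v'}\rangle\ge\eta=T^{-o(1)}$ on every edge. Then there is a subgraph with $T^{-o(1)}|\mathcal E|$ edges such that, for each of its components, some left vertex $v_0$ of $\mathcal E$ satisfies $\langle w_v,w_{v_0}\rangle\ge T^{-o(1)}$ for all left vertices $v$ of the component.
\end{lemma}

\begin{proof}
By a diagonal argument it is enough to keep $T^{-O(\epsilon)}|\mathcal E|$ edges for each fixed small $\epsilon$. For a set $U$ of non-isolated vertices let $e(U)$ be the number of edges inside $U$ and $\mathrm{vol}(U)$ the sum of the degrees. Choose $U$ maximizing $e(U)/\mathrm{vol}(U)^{1+\epsilon}$. Comparison with the whole graph gives $e(U)\ge T^{-O(\epsilon)}\mathrm{vol}(U)$. We shall find a $v_0$ that serves the left ends of $T^{-O(\epsilon)}e(U)$ edges inside $U$. We then keep those edges, delete all edges meeting $U$ from $\mathcal E$, and repeat.

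Let $\lambda$ be the uniform probability on the edges inside $U$, and let $m(v)$ be the measure of the edges at $v$. Comparing $U$ with $U\setminus\{v\}$ gives $\deg(v)/\mathrm{vol}(U)\le m(v)$. By maximality, for $S\subset U$,
\begin{equation}\label{sse}
\lambda(\text{edges inside }S)\le m(S)^{1+\epsilon}.
\end{equation}
Run the simple random walk inside $U$. Take a measure of mass at most $1$ on one side, with density at most $\varrho\ge T^\epsilon$ with respect to $m$, and put $\varrho'=\varrho^{1-\epsilon/4}$. The part of density at most $\varrho'$ keeps this property after a step. The remainder lives on a set of measure at most $1/\varrho'$, and its image exceeds $\varrho'$ on another such set. By \eqref{sse} the mass moved from the first set to the second is at most $\varrho(2/\varrho')^{1+\epsilon}\le4\varrho^{-\epsilon/2}$. Hence after $2n=O_\epsilon(1)$ steps from any vertex, the density is at most $T^\epsilon$ once a mass $O(T^{-\epsilon^2/2})$ has been discarded.

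The two-step operator is positive semidefinite, so Jensen's inequality gives $\E\langle w_{v_0},w_{v_{2n}}\rangle\ge\eta^{2n}$ for the stationary walk started on the left. So from some $v_0$ the walk ends, with probability at least $\eta^{2n}/2$, at a vertex $v$ with $\langle w_v,w_{v_0}\rangle\ge\eta^{2n}/2$. These vertices have $m$-measure at least $T^{-\epsilon-o(1)}$.
\end{proof}

In sections \ref{sec-sep} and \ref{sec-pred} we argue by contradiction along a sequence $T\to\infty$. To keep track of sets of density $T^{-o(1)}$ we use Hrushovski's coarse dimension \cite{Hr}; see \cite[\S2.1]{BB} for a self-contained account. We pass to an ultrapower of the usual universe of analysis, with a well-ordering, and name the countably many given data by constants.

\begin{definition}[Dimension]
For an ultraproduct $A$ of finite sets, $\dim A$ is the ultralimit of $\log|A|/\log T$. For tuples $a,b$, we let $\dim(a\mid b)$ be the infimum of $\dim A$ over the sets $A\ni a$ definable from $b$. We say that $b$ \emph{determines} $a$ if $\dim(a\mid b)=0$.
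\end{definition}

This behaves like conditional entropy. It decreases when more is given, and it has the following standard properties.
\begin{enumerate}
\item $\dim(a,b\mid c)=\dim(b\mid c)+\dim(a\mid b,c)$.
\item A non-empty set $A$ definable from $b$ contains an element $a$ which is \emph{generic} over $b$, meaning that $\dim(a\mid b)=\dim A$.
\item Given $a,b,c$, there is an $a'$ such that $(a',b)$ satisfies the same first order statements as $(a,b)$, and $\dim(a'\mid b,c)=\dim(a\mid b)$.
\end{enumerate}
We call $a'$ a \emph{copy of $a$ over $b$}, and we always take $c$ to be everything constructed before it. The \emph{deficiency} of $a\in A$ over $b$ is $\dim A-\dim(a\mid b)$.

We write $[y]_\kappa$ for the point nearest to $y$ in a fixed maximal $T^{-\kappa}$-separated set; all such exponents will be rational. We let $\cX$ be a maximal $T^{-2}$-separated subset of $\{\hgt\le T\}$, so that $\dim\cX=6$. Since $\mu_G$ is invariant, if $g\in G$ has norm $O(T^{1/2})$ and $z\in\cX$ has deficiency at most $e<1/2$ over $g$, then
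\begin{equation}\label{height}
\hgt(zg)\le T^{e+o(1)}.
\end{equation}

\section{Sparse samples: separation}\label{sec-sep}

We begin with a projection inequality. Let $k=6r$. Let $\tau_1,\dots,\tau_k\in[0,1]$, and let $q_1,\dots,q_{3r}$ be quadratic polynomials with bounded coefficients. We assume that these data are in \emph{general position}: every fixed non-zero integer polynomial in the $\tau_i$ and the coefficients of the $q_j$ has absolute value at least $T^{-o(1)}$.

An element $\xi\in\mathfrak g^k$ is a tuple of polynomials $\xi_i(s)$. Put
\[
U_j\xi=\big(\xi_i(q_j(\tau_i))\big)_i,\qquad P_j\xi=\big(\xi_i(q_j(\tau_i)),\ \xi_i'(q_j(\tau_i))\big)_i.
\]
Let $V\subset\mathfrak g^k$ be the space of tuples of constants $(b(\tau_i))_i$, with $b$ a polynomial of degree at most two, and let $L=V+\R(s,\dots,s)$.

\begin{lemma}[Projections]\label{projection}
Let $\xi\in\mathfrak g^k$ be bounded. Round $\xi$ and its linear images to precision $T^{-\gamma}$, and take all dimensions over a tuple containing the data above. Put $D=\dim(\xi)$, and $\phi(K)=\dim(\xi\mid\xi\bmod K)$ for a subspace $K$. If $\phi(L)=4\gamma$, then
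\[
\E_j\dim(U_j\xi)\ge\frac{D+5\gamma}3-\frac Dr,\qquad \E_j\dim(P_j\xi)\ge\frac{2D+4\gamma}3-\frac Dr.
\]
\end{lemma}

\begin{proof}
All subspaces below depend rationally on the data, so the non-zero angles between them are at least $T^{-o(1)}$. Additivity of dimension therefore gives
\begin{equation}\label{super}
\phi(K)+\phi(K')\le\phi(K+K')+\phi(K\cap K').
\end{equation}
Also $\phi(V)=3\gamma$, because $V$ has codimension one in $L$.

Split the $q_j$ into $r$ triples and consider one of them, say $q_1,q_2,q_3$. Let $\mathcal R\subset\R^k$ consist of the values at the $\tau_i$ of the rational functions which vanish at infinity and have denominator $(q_1-q_2)(q_2-q_3)(q_3-q_1)$. The $r$ spaces $\mathcal R$ are linearly independent, since their denominators are coprime and $k=6r$. Call a subspace $Z$ attached to each triple \emph{small} if the coefficient of $s^2$ embeds $(Z+L)/L$ in $\mathcal R$. The $r$ spaces $(Z+L)/L$ are then independent, so by \eqref{super} the average of $\phi(Z+L)-4\gamma$ over the triples is at most $D/r$.

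Let $K_j=\ker U_j$ and $Z=\bigcap_{j\le3}(K_j+V)$, which contains $L$. Since $K_j\cap V=0$, \eqref{super} gives
\[
\sum_{j\le3}(\phi(K_j)+3\gamma)\le\sum_{j\le3}\phi(K_j+V)\le2D+\phi(Z).
\]
An element of $Z$ takes the values $b_j(\tau_i)$ at $s=q_j(\tau_i)$, for some polynomials $b_j$ of degree at most two. Its coefficient of $s^2$ is $\sum_jb_j/\prod_{l\ne j}(q_j-q_l)$, which lies in $\mathcal R$. If this vanishes, then
\[
\frac{b_1-b_2}{q_1-q_2}=\frac{b_1-b_3}{q_1-q_3}.
\]
This function has no poles and is bounded, so it is constant, and the element lies in $L$. Thus $Z$ is small. Since $\dim(U_j\xi)=D-\phi(K_j)$, the first inequality follows.

Now let $K_j=\ker P_j$, the space of tuples $(v_i(s-q_j(\tau_i))^2)_i$. It meets $L$ trivially. Put $Z_2=K_2\cap(L+K_1)$ and $Z_3=K_3\cap(L+K_1+K_2)$. Three applications of \eqref{super} give
\[
4\gamma+\sum_{j\le3}\phi(K_j)\le D+\phi(Z_2)+\phi(Z_3).
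\]
If $\sum_jv^{(j)}(s-q_j)^2=b+\alpha s\in L$, then evaluating the polar form at $(q_1,q_2)$ gives
\[
v^{(3)}(q_1-q_3)(q_2-q_3)=b+\alpha(q_1+q_2)/2.
\]
So $v^{(3)}\in\mathcal R$, and likewise $v^{(2)}\in\mathcal R$. Hence $Z_2$ and $Z_3$ are small. As $\phi(Z_j)\le\phi(Z_j+L)-4\gamma$, the second inequality follows.
\end{proof}

\begin{theorem}[Separation]\label{separation}
Given $\epsilon,\kappa>0$ there are $k$ and $e>0$ such that the following holds for large $T$. Let $\cT=\{j/H:0\le j<H\}$ with $T^\epsilon\le H\le T^2$, and let $Z\subset X\times\cT^k$ have probability at least $T^{-e}$. Then for some $\btau\in\cT^k$ the set
\[
\{(zh(\tau_i)a(1/T))_{i\le k}:(z,\btau)\in Z\}\subset X^k
\]
cannot be covered by $T^{3-\epsilon}$ balls of radius $T^{-\kappa}$.
\end{theorem}

\begin{proof}
We may assume that $\epsilon<1$ and that $\kappa<\epsilon/8$ is rational. Take $\gamma$ small in terms of $\kappa$, with $1/\gamma$ and $\kappa/2\gamma$ integers. Then take $r$ large, and $k=6r$. If no $e$ works, we obtain a generic $(z,\btau)\in\cX\times\cT^k$ for which the tuple in the statement, at precision $T^{-\kappa}$, has dimension at most $3-\epsilon$ over $\btau$. Let $\lambda$ be generic in $[1,2]\cap T^{-2}\Z$ over $(z,\btau)$, and put
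\[
Y_t(z)=(zh(\tau_i)a(\lambda T^{-t}))_{i\le k},\qquad E(t,x)=\dim([Y_t(z)]_x\mid\btau).
\]
Thus $E(1,\kappa/2)\le3-\epsilon+\kappa$. We claim that for $2\kappa\le t\le1-\gamma$ and $3\gamma\le x\le\kappa$,
\begin{equation}\label{heat}
E(t+\gamma,x)\ge\frac{E(t,x-\gamma)+E(t,x)+E(t,x+\gamma)}3+3\gamma-\frac{16}r.
\end{equation}
Granting this, iterate it from $(1,\kappa/2)$ down to $t=2\kappa$. The variable $x$ performs a symmetric random walk with at most $1/\gamma$ steps of size at most $\gamma$, so it leaves $[3\gamma,\kappa]$ with probability $O(\gamma/\kappa^2)$. Since $E\ge0$, we get $E(1,\kappa/2)\ge3-7\kappa$, a contradiction.

We now prove \eqref{heat}. By \eqref{height} all the points involved have height $T^{o(1)}$, so we may use exponential coordinates. Let $z_1,\dots,z_{3r}$ be copies of $z$ over $([z]_t,\lambda,\btau)$. By \eqref{adjoint},
\[
Y_t(z_j)_i=Y_t(z)_i\,h(q_j(\tau_i))\,(I+O(T^{-t})),
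\]
where $q_j$ is a quadratic polynomial with bounded coefficients in $T^{-t}\Z$. Over all earlier data $z_j$ has dimension $6-3t$, and $q_j$ leaves $O(T^{6-6t})$ possibilities for it. So the $q_j$ are jointly generic over $(z,\lambda,\btau)$. In particular the data are in general position, and conditioning on the $q_j$ does not change the numbers $E(t,\cdot)$. From now on we condition on them and on $\btau$.

Let $C_0,C_1,C_2$ be $Y_t(z)$ rounded at the exponents $x-\gamma,x,x+\gamma$, and write $Y_t(z)=C_0\exp\xi$. Terms of second order in $\xi$ are $O(T^{-x-\gamma})$. Now $Y_{t+\gamma}(z_j)=Y_t(z_j)a(T^{-\gamma})$. By \eqref{adjoint}, it follows that $[Y_{t+\gamma}(z_j)]_x$ determines $C_0$, $[P_j\xi]_x$ and $[U_j\xi]_{x+\gamma}$. The first two of these are determined by $C_1$. As $z_j$ is a copy of $z$,
\begin{equation}\label{slice}
E(t+\gamma,x)\ge\dim C_0+\dim([P_j\xi]_x\mid C_0)+\dim([U_j\xi]_{x+\gamma}\mid C_1).
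\end{equation}

For $x'=x-\gamma$ and $x'=x$ we apply Lemma \ref{projection} to $T^{x'}(\xi-[\xi]_{x'})$, over $C_0$ and over $C_1$ respectively. The values of $D$ are $\dim(C_1\mid C_0)$ and $\dim(C_2\mid C_1)$, and both are at most $\dim(z,\lambda)=8$. To check the hypothesis, condition further on $([z]_{t+x'},[\lambda]_{x'})$. The remaining variation of $(z,\lambda)$ moves the vector along $L$, up to $O(T^{-\gamma})$, so its class modulo $L$ is determined. The vector itself then determines $([z]_{t+x'+\gamma},[\lambda]_{x'+\gamma})$, which still has dimension $4\gamma$. Hence $\phi(L)=4\gamma$. Averaging \eqref{slice} over $j$ gives \eqref{heat}.
\end{proof}

\section{Sparse samples: prediction}\label{sec-pred}

In this section we prove Theorem \ref{maximal}. Suppose that it fails for some small rational $\epsilon$. Then along a sequence $T\to\infty$ there is a correlation of size $T^{-o(1)}$ on a set of measure $T^{-o(1)}$. Taking real and imaginary parts and changing signs, we may assume that the $b\in\cB$ are real and that the correlation is positive.

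Put $\zeta=\epsilon/100$. Let $\kappa_*$ be small in terms of $\epsilon$, with $\zeta/\kappa_*$ an integer. Let $J$ be large in terms of $\kappa_*$, and put $\kappa_0=25^{-J}\kappa_*$. Let $\Theta$ be the set of multiples of $\kappa_0/4$ in $[0,\zeta]$. Implied constants in bounds for dimensions depend only on $\epsilon$.

Let $\cQ$ be the set of \emph{lines} $q(\tau)=r+s\tau$ with integers $0\le r,s<T^\zeta$, and put
\[
y_\tau(q)=zh(\tau)a(1/T)h(q(\tau)).
\]
We call $\tau\mapsto f(y_\tau(q))$ the \emph{word} of $(z,q)$. Up to $O(T^{\zeta-1})$ it is the word of $(zh(r/T)a(1+s/T),0)$. Since $\mu_G$ is invariant, there is $\eta=T^{-o(1)}$, tending to zero, such that for a proportion $\eta$ of the pairs $(z,q)\in\cX\times\cQ$ the word has correlation at least $\eta$ with some $b(z,q)\in\cB$.

Think of $f(zh(\tau)a(1/T)h(s))$ as a function on the $(\tau,s)$-plane. It can be predicted along many lines. We shall show that the predictions for boundedly many lines cost little more than the prediction for one, and that they predict a whole strip. The columns of the strip are continuous pieces of horocycle, to which Lemma \ref{few} applies.

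Let $I_\theta=I_\theta(\tau)$ be the dyadic interval of length $2^{-\lfloor\theta\log_2T\rfloor}$ containing $\tau$. We call it a \emph{window}, and identify it with its intersection with $\cT$. The \emph{germ} $[q]_I$ consists of $I$ and the values of $q$ at its endpoints, rounded to multiples of $\eta^2$. On $I_\theta$ there are at most $T^{2\zeta-\theta+o(1)}$ germs, and $O(T^\theta)$ lines have a given germ.

If $\Omega$ is a function on a window containing $\tau$, we write $\Omega_\theta$ for its restriction to $I_\theta(\tau)$. We have $\dim(\Omega_\theta\mid\Omega_{\theta-\sigma})\le\sigma$, so that
\[
\dim(\Omega_{\theta-\sigma}\mid\Omega_\theta)\le\dim\Omega_{\theta-\sigma}-\dim\Omega_\theta+\sigma.
\]
The right side telescopes. Hence, if $\dim\Omega\le4$ and $\sigma\in\Theta$, every range of admissible exponents of length $\Delta\ge4\sigma$ contains $\theta-\sigma,\theta\in\Theta$ with
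\begin{equation}\label{plateau}
\dim(\Omega_{\theta-\sigma}\mid\Omega_\theta)\ll\sigma/\Delta.
\end{equation}

Our first task is to make the prediction on a window depend only on the germ there.

\begin{lemma}[Local predictions]\label{local}
There are a generic $(z,q,\tau)\in\cX\times\cQ\times\cT$ and a function $\Omega:\cT\to[-1,1]$ with $\dim\Omega\le3-\epsilon$, such that
\begin{enumerate}
\item[(i)] $(z,[q]_{I_\theta})$ determines $\Omega_\theta$ for each $\theta\in\Theta$;
\item[(ii)] $\E_{\tau'\in I_{2\zeta}}\,\Omega(\tau')f(y_{\tau'}(q)h(s))\ge T^{-o(1)}$ for some $|s|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We go through $\Theta$ from the shortest windows to the longest. At each stage we construct partially defined \emph{labels} $\omega(z,[q]_I)$ and $\omega(b,I)$, which are functions on $I$. They will agree, with $b=b(z,q)$, for a proportion $T^{-o(1)}$ of the triples $(z,q,I)$. We regard such a triple as an edge from the left vertex $(z,[q]_I)$ to the right vertex $(b(z,q),I)$.

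For $\theta=\zeta$, attach to a right vertex the vector $b|_I$, and to a left vertex the word on $I$ of one line with that germ. A proportion $T^{-o(1)}$ of the edges have inner product at least $\eta/4$. Apply Lemma \ref{cluster} to these, and label each component by the vector of its $v_0$.

Let $I'$ be a window of the next length. A germ on $I'$ leaves $O(1)$ possibilities for the germ on each $I\subset I'$. For each left vertex and each $I$ we guess one of them. By a random choice we can make the guess correct for a positive proportion of the previous agreements. Every vertex now carries a string of labels indexed by the $I\subset I'$. We view strings as vectors, the inner product being the proportion of places where both are defined and equal. Again we apply Lemma \ref{cluster} to the edges with a large inner product. We label each component by the concatenated string of its $v_0$, extended by zero.

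At $\theta=0$ the common label $\Omega$ is a function of $b$, so it takes $O(T^{3-\epsilon})$ values. By construction each left label restricts to the left label of the guessed germ on a proportion $T^{-o(1)}$ of the windows one stage below. At the lowest stage it correlates with the word of a line within $O(\eta^2)$ of $q$. This correlation persists on a proportion $T^{-o(1)}$ of the windows $I_{2\zeta}$, where the difference of the two lines is constant up to $O(T^{-\zeta})$. We have thus defined a set of triples $(z,q,\tau)$ of density $T^{-o(1)}$, and we take a generic element.
\end{proof}

\begin{definition}[Descriptions]
A \emph{description} with parameters $(\theta^+,\kappa,\ell,e,R)$ consists of a quadruple $(z,q,\tau,\tau^*)$ with $\tau^*\in I_{2\zeta}(\tau)$, a tuple of integers $\bt$, and a vector valued function $\Omega$ on $I_{\theta^+}(\tau)$, such that
\begin{enumerate}
\item[(a)] $(z,q,\tau,\tau^*)$ has deficiency at most $e$ over $\bt$ in the set of all such quadruples;
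\item[(b)] $(z,[q]_{I_\theta},\bt)$ determines $\Omega_\theta$ for $\theta\in\Theta\cap[\theta^+,\zeta/2]$;
\item[(c)] $\dim\Omega\le R+\theta^+$;
\item[(d)] $\dim\big([y_\tau(q)a(T^\ell)]_\kappa\bigm|\Omega_{\zeta/2},\bt,\tau,\tau^*,[y_{\tau^*}(q)a(T^\ell)]_\ell\big)\le e$.
\end{enumerate}
\end{definition}

So a description recovers a sample point to precision $T^{-\kappa}$, at cost about $R$ and with error $e$. To contradict Theorem \ref{separation} we need $R<3$, with $\kappa$ fixed and $e$ arbitrarily small.

\begin{proposition}[A first description]\label{first}
There is a description with $\theta^+\le\zeta/4$, $\kappa=\ell=\kappa_0$, $e\ll\kappa_0^2$ and $R=3-9\epsilon/10$.
\end{proposition}

\begin{proof}
Write $\kappa=\kappa_0$ and $K=T^\kappa$, and start from Lemma \ref{local}. By \eqref{plateau} there are $\theta_1\in[\kappa,\zeta/4]$ and $\theta_0\in[\zeta/2+\kappa,\zeta]$ with
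\begin{equation}\label{two}
\dim(\Omega_{\theta_i-\kappa}\mid\Omega_{\theta_i})\ll\kappa\qquad(i=0,1).
\end{equation}
Let $\tau'$ be a copy of $\tau$ over $(z,q,\Omega,I_{\theta_1-\kappa})$, and put $I'=I_{\theta_1}(\tau')$ and $I^*=I_{\theta_0-\kappa}(\tau)$. Let $(q_*,\Omega^*)$ be a copy of $(q,\Omega)$ over $(z,\tau,[q]_{I_{\theta_0}},\Omega_{\theta_0})$. Finally let $(q_j,\tau_j,\Omega^j)$, $0\le j\le n$, be copies of $(q,\tau,\Omega)$ over
\[
B=(z,\ \tau',\ [q]_{I'},\ \Omega|_{I'},\ q_*,\ \Omega^*,\ I^*).
\]
Here $n=\lceil c/\kappa\rceil$, with $c$ small in terms of $\epsilon$. The $q_j$ form a narrow pencil of lines which meet over $I'$, and the transversal $q_*$ crosses $q_j$ at $\tau_j\in I^*$.

The functions $\Omega^j$ and $\Omega^*$ have the same restriction $\omega_j$ to $I_{\theta_0}(\tau_j)$. By \eqref{two}, given these $n+1$ windows and $\omega_0$, the tuple $(\omega_1,\dots,\omega_n)$ has dimension $O(\kappa)$. By additivity, one of the $\omega_j$ has dimension $O(\kappa/n)$ given the windows and all the others. Renumber the copies so that it is $\omega_0$. Then, for some rational $0<e_0\ll\kappa^2$,
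\begin{equation}\label{residual}
\dim\big(\omega_0\bigm|\omega_1,\dots,\omega_n,I_{\theta_0}(\tau_0)\big)<e_0.
\end{equation}

Let $t_j$ be the integer part of $q_j-q_1$ at the left end of $I^*$. Then $t_j\ll K$, and $q_j-q_1=t_j+O(1)$ on $I_{\theta_1}$. Our description will have the line $q_1$, the tuple $\bt=(t_2,\dots,t_n)$, the exponent $\theta^+=\theta_1$, and the function $\tilde\Omega=(\Omega^1,\dots,\Omega^n)|_{I_{\theta_1}}$. Property (b) follows from Lemma \ref{local}(i). The $\Omega^j$ agree on $I'$, so \eqref{two} gives $\dim\tilde\Omega\le3-\epsilon+\theta_1+O(n\kappa)$. This is (c).

Let $m$ be the slope of $q_*-q_1$, which is $O(T^{\theta_0})$, rounded to a multiple of $T^{\theta_0-\kappa}$. Like each $t_j$, it has $O(K)$ possible values. We claim that
\begin{equation}\label{generic}
(z,q_1,\tau_0,m,t_0,\bt)\ \text{ is generic in the product of the ranges.}
\end{equation}
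Put $\chi=\dim\cT$. By construction
\[
\dim(z,q,\tau,\tau',q_*)=6+2\zeta+\chi+(\chi-\theta_1+\kappa)+\theta_0.
\]
Listing in turn $z$, $q_*$, $I^*$, $\tau'$, and the slope and the value of $[q]_{I'}$, we find
\[
\dim B\le6+2\zeta+(\theta_0-\kappa)+(\chi-\theta_1+\kappa)+(\theta_0-\theta_1)+\kappa,
\]
because these determine the two functions in $B$. Hence each $(q_j,\tau_j)$ has dimension at least $\theta_1+\chi-\theta_0$ over $B$ and the other copies. Now $q_*$ has dimension $\theta_0$ over $(z,q_1,\tau_1)$, so $m$ is generic over this triple, and $|m|=T^{\theta_0-o(1)}$. A crossing with $q_*$ therefore confines $\tau_j$ to $T^{\chi-\theta_0+o(1)}$ values. Also $I^*$ is at distance $T^{\kappa-\theta_1-o(1)}$ from $\tau'$, so $t_j$ confines $q_j$ to $T^{\theta_1-\kappa+o(1)}$ values. It follows that each of $t_2,\dots,t_n$ adds dimension $\kappa$, and that $(t_0,\tau_0)$ adds $\kappa+\chi-\theta_0$. Forgetting $\tau_1$ costs at most $\chi-\theta_0$, since
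\begin{equation}\label{crossing}
m(\tau_j-\tau_0)=t_j-t_0+O(1).
\end{equation}
This proves \eqref{generic}.

Put $I=I_{2\zeta}(\tau_0)$. By \eqref{residual} and \eqref{crossing}, $\omega_0|_I$ belongs to a list $\mathcal L(t_0,m)$ of at most $T^{e_0}$ functions $I\to[-1,1]$, where the family $\mathcal L$ is definable from $(\tilde\Omega_{\zeta/2},\bt,I)$. From now on $\tau$ is a variable in $I$, and $y_\tau=y_\tau(q_1)$. By Lemma \ref{local}(ii), some member of $\mathcal L(t_0,m)$ has correlation $T^{-o(1)}$ with $f(y_\tau h(s))$ for some $s=t_0+O(1)$. By continuity this holds on an interval of $s$ of length $T^{-o(1)}$. By \eqref{generic} the same is true for a proportion $T^{-o(1)}$ of all pairs $(t_0,m)$. Averaging over the lists,
\[
\E_{|s|\le CK}\,\E_\omega\,\big|\E_{\tau\in I}\,\omega(\tau)f(y_\tau h(s))\big|^2\ge T^{-e_0-o(1)}.
\]
Here $C$ is a constant, and $\omega$ is drawn from the lists $\mathcal L(t,m)$ with $m$ uniform and $t=s+O(1)$.

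Expand the square. For a proportion at least $T^{-2e_0}$ of the pairs $(\tau,\tau^*)\in I^2$ we get
\[
\big|\E_s\,c(s)f(y_{\tau^*}h(s))f(y_\tau h(s))\big|\ge T^{-2e_0},\qquad c(s)=\E_\omega\,\omega(\tau)\omega(\tau^*).
\]
Choose a generic such pair. Then (a) holds with $e=2e_0$. The function $c(s)f(y_{\tau^*}h(s))$ is known to within $O(T^{-3e_0})$ from $(\tilde\Omega_{\zeta/2},\bt,\tau,\tau^*)$ and $[y_{\tau^*}a(K)]_{\kappa+3e_0}$. The last of these has dimension at most $9e_0$ over $[y_{\tau^*}a(K)]_\kappa$. By \eqref{height}, Lemma \ref{few} applies with $R=T^{3e_0}$ to the point $y_\tau h(-CK)a(2CK)$. It leaves $T^{O(e_0)}$ possibilities for $[y_\tau a(K)]_\kappa$, which is (d).
\end{proof}

The next step multiplies $\kappa$ by $25$ and $e$ by less than $25^2$.

\begin{proposition}[Amplification]\label{amplify}
Consider a description with $\theta^+,\kappa/4,\ell\in\Theta$ and
\[
\kappa\le\kappa_*,\quad\kappa\le\ell\le2\kappa,\quad e\le\kappa/1000,\quad\theta^++\sqrt\kappa\le\zeta/2,\quad R\le3.
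\]
Then there is one with parameters $(\tilde\theta,\ 25\kappa,\ \ell+25\kappa,\ 301e,\ R+O(\sqrt\kappa))$, where $\tilde\theta\in\Theta$ and $\tilde\theta\le\theta^++\sqrt\kappa$.
\end{proposition}

\begin{proof}
For $j=1,\dots,100$ in turn we make the following construction. Put $\sigma=\ell+j\kappa/4$. By \eqref{plateau} choose $\theta=\theta_j\in[\theta^++\sigma,\theta^++\sqrt\kappa]$ with $\dim(\Omega_{\theta-\sigma}\mid\Omega_\theta)\ll\sqrt\kappa$. Let $\tau'$ be a copy of $\tau$ over $(z,q,\bt,\Omega_{\theta-\sigma})$, and put $I'=I_\theta(\tau')$. By (a) and (b), $\tau'$ has deficiency at most $e$ in $I_{\theta-\sigma}$ over all earlier data. In particular
\begin{equation}\label{far}
T^{\sigma-\theta-e-o(1)}\le|\tau-\tau'|\ll T^{\sigma-\theta},
\end{equation}
and $q$ has deficiency at most $2e$ over $(z,\tau,\tau^*,\tau',\bt)$. Let $(q_j,\Omega^j)$ be a copy of $(q,\Omega_{\theta-\sigma})$ over
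\[
(z,\tau,\tau^*,\tau',\bt,[q]_{I'},\Omega|_{I'}).
\]
The last entry is determined by the others. So $q_j$ has dimension at least $\theta-2e$ over all earlier data.

Let $t_j$ be the integer part of $(q_j-q)(\tau)$. The line $q_j-q$ is bounded on $I'$, so $t_j\ll T^\sigma$ and $q_j-q=t_j+O(1)$ on $I_\theta(\tau)$. By \eqref{far}, $t_j$ confines $q_j$ to $T^{\theta-\sigma+e+o(1)}$ values. Hence $t_j$ has dimension at least $\sigma-3e$ over all earlier data, and $|t_j|\ge T^{\sigma-3e-o(1)}$.

The new description keeps $(z,q,\tau,\tau^*)$ and appends $t_1,\dots,t_{100}$ to $\bt$. Its function is the restriction of $(\Omega,\Omega^1,\dots,\Omega^{100})$ to $I_{\tilde\theta}$, where $\tilde\theta=\max\theta_j$. Each $t_j$ increases the deficiency in (a) by at most $3e$. On subwindows of $I_{\tilde\theta}$ the germ of $q_j$ is determined by $t_j$ and the germ of $q$, which gives (b). Since $\Omega^j$ agrees with $\Omega$ on $I'$, the choice of $\theta_j$ gives $\dim(\Omega^j\mid\Omega)\ll\sqrt\kappa$, and (c) follows.

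It remains to check (d). Put $\ell'=\ell+25\kappa$, $q_0=q$ and $t_0=0$. As $t_j\ll T^{\ell'}$, the point $[y_{\tau^*}(q)a(T^{\ell'})]_{\ell'}$ and $t_j$ determine $[y_{\tau^*}(q_j)a(T^\ell)]_\ell$. The old property (d) holds for each copy. So over the new data the $101$ points $[y_\tau(q_j)a(T^\ell)]_\kappa$ have dimension at most $101e$. Put $y=y_\tau(q)a(T^\ell)$ and $\rho=T^{-\kappa}$. These points are within $O(\rho)$ of $yh(t_jT^{-\ell})$, and by \eqref{height} they have height at most $T^{e+o(1)}$. By Lemma \ref{interp} they determine $[ya(T^{25\kappa})]_{25\kappa}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maximal}]
Start from Proposition \ref{first} and apply Proposition \ref{amplify} $J$ times. At every stage $e\ll\kappa^2$, and the total increase of $\theta^+$ and of $R$ is $O(\sqrt{\kappa_*})$. So the hypotheses persist if $\kappa_*$ is small. We reach a description with
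\[
\kappa=\kappa_*,\qquad\ell\le2\kappa_*,\qquad R\le3-4\epsilon/5,\qquad e\ll(301/625)^J.
\]

Let $k$ be given by Theorem \ref{separation} for $\epsilon/4$ and $\kappa_*$; it does not depend on $J$. Let $\tau_1,\dots,\tau_k$ be copies of $\tau$ over $(z,q,\tau^*,\bt,\Omega)$. They lie in $I=I_{2\zeta}(\tau^*)$. Over $C=(q,\tau^*,\bt)$ the pair $(z,\btau)$ has deficiency at most $(k+1)e$ in $\cX\times I^k$. By (c) and (d), for large $J$,
\[
\dim\big(([y_{\tau_i}(q)a(T^\ell)]_{\kappa_*})_{i\le k}\bigm|\btau,C\big)\le R+\zeta/2+3\ell+ke<3-\epsilon/2.
\]
So there is a set $Z\subset\cX\times I^k$ of density at least $T^{-(k+1)e-o(1)}$ on which, for each fixed $\btau$, this tuple takes at most $T^{3-\epsilon/2}$ values.

Write $\tau=\tau_I+|I|\tau'$ with $0\le\tau'<1$, and let $s$ be the slope of $q$. Then
\[
y_\tau(q)a(T^\ell)=zg\,h(\tau')a(1/T'),\qquad T'=(1+s/T)|I|T^{1-\ell},
\]
where $g$ depends only on $q$ and $I$. We have $T^{1-3\zeta}\le T'\le T^{1-\zeta}$. Replace $Z$ by its $T^{-2}$-neighbourhood and translate it by $g$. For $J$ large we obtain a contradiction with Theorem \ref{separation} at the scale $T'$.
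\end{proof}

\section{Non-concentration at products}\label{sec-products}

We now show that the pieces of horocycle which occur in the bilinear sum rarely fall in a given set of small measure. We use the decoupling theorem for the cone in $\R^3$ \cite[Theorem 1.2]{BD}. It says that if the $F_i$ have Fourier supports in boundedly overlapping $1\times\omega^{-1}\times\omega^{-2}$ boxes along a truncated cone, then $\|\sum F_i\|_6\le\omega^{o(1)}(\sum\|F_i\|_6^2)^{1/2}$.

\begin{proposition}\label{flat}
Let $M,H$ be positive integers and $T=MH$, with $T^3\le N\le HT^3$. Let $Y=\hgt(xa(N))\le N$. Let $B\subset X$, and let $B^+$ be its $1/T$-neighbourhood. The number of pairs $(m,n)$ with $M\le m<2M$, $0\le n\le N/M$ and $xh(mn)a(mH)\in B$ is at most
\[
N^{1+o(1)}\,Y\big(\mu_G(B^+)^{1/2}+(T^3/N)^{1/6}\big).
\]
\end{proposition}

\begin{proof}
Let $x=\Gamma g_0$ and $g_N=g_0a(N)$. Comparing volumes, for $R\ge1$ we have
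\begin{equation}\label{lattice}
|\{\gamma\in\Gamma:\|g_N^{-1}\gamma g_N\|\le R\}|\ll YR^2.
\end{equation}

We first treat continuous time. Fix $m$, and put $z=xa(mH)$ and $S=N/T\ge T^2$. Suppose that $|s|,|s'|\ll S$ and $d(zh(s),zh(s'))\ll1/T$. Then the stabilizer of $z$ contains an element $h(s')(I+O(1/T))h(-s)$. If $c\ll1/T$ is its lower left entry, the corresponding matrix in \eqref{lattice} has norm $O(1+|c|S)$. A given element confines $s$ to an interval of length $O(\min(S,1/(|c|T)))$, and then confines $s'$ to one of length $O(1/T)$. Summing dyadically over $c$, the pairs $(s,s')$, counted with multiplicity, have measure $\ll Y(S/T+S^2/T^3)\ll YS^2/T^3$. So the orbit, smoothed at scale $1/T$, has a density of squared $L^2$ norm $O(Y)$. By Cauchy's inequality,
\begin{equation}\label{continuous}
\E_{|s|\ll S}\,1_B(xa(mH)h(s))\ll(Y\mu_G(B^+))^{1/2}.
\end{equation}

Next put $o_{m,n}=xh(mn)a(mHT)$. Averaging over the shifts $n\mapsto n+j$, $0\le j<HT$, we bound the number in the statement by
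\[
\sum_m\sum_{|n|\le N/M}\Psi(o_{m,n}),\qquad\Psi(o)=\E_\tau\,1_B(oh(\tau)a(1/T)),
\]
where $\tau$ runs over the numbers $j/HT$. A ball of radius $1/HT$ contains $O(Y)$ of the $o_{m,n}$. Indeed, suppose that
\[
\gamma g_0h(mn)a(mHT)=g_0h(m'n')a(m'HT)(I+O(1/HT)).
\]
Since $N\le HT^3$, the matrix $g_N^{-1}\gamma g_N$ is bounded. Moreover $\gamma,m,n$ determine $m',n'$ up to $O(1)$ possibilities.

The points $o_{m,n}$ have height $N^{O(1)}$. We can therefore lift them to $O(\log N)$ left translates of the set of $g$ acting on the real line by
\[
g\tau=v-\frac{r^2}{\tau+w},\qquad v,r\in[1,2],\quad w\in[3,4].
\]
We work in one of these charts, with $B$ lifted to $G$ and translated accordingly. Put $l_\sigma=v-2\sigma r+\sigma^2w$ and $\sigma_\tau=r/(\tau+w)$. Then
\[
gh(\tau)a(1/T)=\pm h(g\tau)a(\sigma_\tau^2/T)(I+O(1/T))
\]
and $l_\sigma+\sigma^2\tau=g\tau+(\tau+w)(\sigma-\sigma_\tau)^2$. So if $|\sigma-\sigma_\tau|\le A/T$ with $1\le A\le T^{o(1)}$,
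\begin{equation}\label{jet}
d\big(gh(\tau)a(1/T),\ h(l_\sigma+\sigma^2\tau)a(\sigma^2/T)\big)\ll A^2/T.
\end{equation}

Let $C$ be a large constant. Let $\psi\ge0$ be a Schwartz function with compactly supported Fourier transform and $\psi\ge1$ on $[-C,C]$. Let $b_\sigma$ be the convolution of $T^2\psi(T^2\,\cdot)$ with the indicator of the set of $s$ for which $h(s)a(\sigma^2/T)$ is within $C/T$ of $B$. By \eqref{jet}, $\Psi\ll T^{-1}\sum_\sigma\Phi_\sigma$, where $\sigma\asymp1$ runs over $T^{-1}\Z$ and
\[
\Phi_\sigma(v,r,w)=\psi(v)\psi(r)\psi(w)\,\frac1H\sum_\tau\psi\big(T(\tau+w-r/\sigma)\big)\,b_\sigma(l_\sigma+\sigma^2\tau).
\]
Split $b_\sigma$ smoothly into a part with frequencies $O(HT)$ and parts with frequencies $\asymp\pm\omega T$, for dyadic $H\le\omega\ll T$. All these parts are bounded.

The low part of $b_\sigma$ is an average of $b_\sigma$ at scale $1/HT$, which is the spacing of the $\tau$. By \eqref{jet} its contribution to $\Psi(g)$ is at most
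\[
T^{o(1)}\int_{-1}^21_{B'}(gh(\tau)a(1/T))\,d\tau+T^{-1},
\]
where $B'$ is the $T^{o(1)-1}$-neighbourhood of $B$. Enlarging the radius of a neighbourhood by a factor $A$ multiplies its measure by $O(A^3)$. Summing over $m,n$ and applying \eqref{continuous} to $B'$, we get an acceptable contribution.

The part $\Phi_{\sigma,\omega}$ has bounded $L^6$ norm, and its frequencies have the form
\[
\varrho\,(1,-2\sigma,\sigma^2)+O(T)\,(0,-1,\sigma)+O(1),\qquad|\varrho|\asymp\omega T.
\]
The first vector generates a cone and the second is tangent to it. For $\sigma$ in an interval of length $1/\omega$, these frequencies lie in a single box of dimensions $\asymp\omega T\times T\times T/\omega$ along the cone. There are $O(\omega)$ such intervals, and each contributes $O(1/\omega)$ in $L^6$ to $F_\omega=T^{-1}\sum_\sigma\Phi_{\sigma,\omega}$. Decoupling gives $\|F_\omega\|_6\le T^{o(1)}\omega^{-1/2}$. Since $F_\omega$ has frequencies $O(\omega T)$ and $\omega\ge H$, the separation of the points gives
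\[
\sum_{m,n}|F_\omega(o_{m,n})|^6\ll Y(\omega T)^3\|F_\omega\|_6^6\le YT^{3+o(1)}.
\]
There are $O(N)$ points, so H\"older's inequality finishes the proof.
\end{proof}

\section{Large closure of prime orbits}\label{sec-closure}

\begin{proof}[Proof of Theorem \ref{bilinear}]
We may assume that $M$ is an integer. Choose a power of two $H$ with $T=MH\asymp N^{1/3-\epsilon/10}$. Then $H\gg N^{9\epsilon/10}$ and $T^3\le N\le HT^3$. Shifting $n$ by $0\le j<H$, we bound the sum by
\[
\sum_m\sum_{n\le N/M}\big|\E_j\,\beta_{n+j}f\big(z_{m,n}h(j/H)a(1/mH)\big)\big|+O(T),
\]
where $z_{m,n}=xh(mn)a(mH)$. Let $\cB$ consist of the sequences $(\beta_{n+j})_j$. There are at most $N^{1-\epsilon}\le T^{3-\epsilon}$ of them if $M\ge N^\epsilon$, and there is only one if $\beta$ is constant.

Let $\delta_0$ be the exponent from Theorem \ref{maximal}, and $\delta_1=\delta_0/10$. Let $B$ be the set of $z$ for which some member of $\cB$ has correlation at least $T^{-\delta_1}$ with $f(zh(\tau)a(1/T'))$, for some $T'\in[T,2T]$. For a small constant $c$, half of this correlation survives if we move $z$ by $cT^{-1-\delta_1}$ and $T'$ by $cT^{1-\delta_1}$. Applying Theorem \ref{maximal} to $O(T^{\delta_1})$ values of $T'$, we see that the $cT^{-1-\delta_1}$-neighbourhood of $B$ has measure $O(T^{\delta_1-\delta_0})$. Hence $\mu_G(B^+)\ll T^{4\delta_1-\delta_0}$. By Proposition \ref{flat}, if $\delta$ is small enough only $O(N^{1-\delta})$ of the $z_{m,n}$ lie in $B$. The others contribute $O(NT^{-\delta_1})$.
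\end{proof}

For the rest of the paper let $f\in\cF$ and $c_n=f(xu^n)$, where $x$ may depend on $N$ and $\hgt(xa(N))=N^{o(1)}$. Fix a small $\epsilon>0$ and put $w=N^{1/3-3\epsilon}$. Call $n$ \emph{rough} if it has no prime factor below $w$. The next lemma is the part of the sieve of \cite{DFI} that we need.

\begin{lemma}[Sums over rough numbers]\label{sieve}
Suppose that $\sum_{d\le DN^\epsilon}|\sum_{n\le N/d}c_{dn}|\ll N^{1-\delta}$ for some $\delta>0$. Then for some $\delta'>0$,
\[
\sum_{r\le D}\Big|\sum_{n\le N/r,\ n\ \mathrm{rough}}c_{rn}\Big|\ll N^{1-\delta'}.
\]
\end{lemma}

\begin{proof}
Replace the absolute values by signs, and detect roughness by the sum of $\mu(d)$ over the $d\mid n$ composed of primes below $w$. The terms with $d\le N^\epsilon$ are covered by the hypothesis and the divisor bound. If $d>N^\epsilon$, write $d=md'$, where $m$ is the shortest product of the largest prime factors of $d$ which exceeds $N^\epsilon$. Then $N^\epsilon<m\le N^{1/3-2\epsilon}$. Apart from the bound on the product, the only condition linking $m$ to the other variables is that its least prime factor exceed the greatest prime factor of $d'$. We separate this inequality by Fourier inversion, at the cost of a factor $O(\log N)$. What remains are bilinear sums with coefficients of size $N^{o(1)}$, and Theorem \ref{bilinear} applies.
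\end{proof}

\begin{proof}[Proof of Theorem \ref{closure}]
By the last assertion of Theorem \ref{bilinear}, Lemma \ref{sieve} applies with $D=1$. By Buchstab's theorem there are $(1+\log2+O(\epsilon))N/\log N$ rough numbers up to $N$, and they include the primes in $[w,N]$. So for any non-negative $F\in C_c^\infty(X)+\R$,
\[
\sum_{p<N}F(xu^p)\le\Big((1+\log2+O(\epsilon))\int F\,d\mu_G+o(1)\Big)\frac N{\log N}.
\]
Letting $\epsilon\to0$, we obtain the bound along any sequence of $N$ with $\hgt(xa(N))=N^{o(1)}$. If $x=\Gamma g$ is generic then $g\cdot\infty$ is irrational, so $xa(N)$ returns to a compact set for infinitely many $N$. A weak limit along these $N$ gives no mass to the cusp, hence gives mass one to $\overline{P_x}$.
\end{proof}

\section{Equidistribution of the Hecke orbit}\label{sec-hecke}

For the Hecke orbit, the level $1/2$ for linear sums is due to Sarnak and Ubis \cite[\S7]{SU}. We include a short proof, from the same inputs, of the version with a power saving that we need.

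\begin{proposition}[Linear sums]\label{linear}
Let $x=\Gamma h(t_0)a(1/l)$ with $l=N^{1+o(1)}$. Then
\[
\sum_{d\le N^{1/2-\epsilon}}\Big|\sum_{n\le N/d}c_{dn}\Big|\le N^{1-\epsilon/2+o(1)}.
\]
\end{proposition}

\begin{proof}
Write $f(h(t)a(1/l))=\sum_kf_ke^{2\pi ikt}$. Integration by parts allows us to discard the terms with $|k|>N^{1+o(1)}$. We have
\begin{equation}\label{fourier}
|f_0|\le N^{-1/2+o(1)},\qquad\sum_{k\ne0}|f_k|^4\le N^{-1+o(1)}.
\end{equation}
Both bounds come from the spectral expansion in \cite[\S3]{SU}, where the first is stated. For the second, there is no exceptional spectrum at level one. So the component of $f$ in a representation $\pi$ contributes at most $N^{-1/2+o(1)}|\lambda_\pi(|k|)|$ to $f_k$, times a factor which decays rapidly with the eigenvalue of $\pi$. Here the $\lambda_\pi(k)$ are the Hecke eigenvalues. They satisfy $\sum_{k\le K}|\lambda_\pi(k)|^4\ll K^{1+o(1)}$, with polynomial dependence on the eigenvalue; see \cite[\S7]{SU}. Minkowski's inequality gives \eqref{fourier}.

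The coefficients with $|f_k|>N^{(\epsilon-1)/2}$ have $\sum|f_k|^2\le N^{-\epsilon+o(1)}$. By the large sieve, their contribution to $c_n$ has mean square at most $N^{-\epsilon+o(1)}$ over $n\le N$. Cauchy's inequality and the divisor bound show that this part is acceptable. So is the term $k=0$. For $d$ in a dyadic range $d\asymp D$, the remaining terms contribute at most
\[
N^{(\epsilon-1)/2+o(1)}\sum_{0<|j|\le DN^{1+o(1)}}\min(N,\|j/l\|^{-1})\le DN^{(1+\epsilon)/2+o(1)},
\]
where $j=kd$ and $\|\cdot\|$ is the distance to the nearest integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hecke}]
For $x$ as in Proposition \ref{linear} we have $\hgt(xa(N))\le\max(N/l,l/N)=N^{o(1)}$. So Lemma \ref{sieve} applies with $D=N^{1/2-2\epsilon}$. A rough number up to $N$ has at most three prime factors. Those with three prime factors, and those with two prime factors above $D$, number $O(\epsilon N/\log N)$. Those with exactly two prime factors, both at most $D$, number at most $D^2$. Every other rough composite number has exactly one prime factor in $[w,D]$. Hence
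\[
\sum_{p<N}c_p=\sum_{\substack{n\le N\\n\ \mathrm{rough}}}c_n-\sum_{w\le p\le D}\ \sum_{\substack{n\le N/p\\n\ \mathrm{rough}}}c_{pn}+O\Big(\frac{\epsilon N}{\log N}\Big)=O\Big(\frac{\epsilon N}{\log N}\Big)
\]
for large $N$. Since $\epsilon$ and $f\in\cF$ are arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{linnik}]
The function $F(\Gamma g)=\sum_{\gamma\in\Gamma}1_U(\gamma g)$ is bounded, compactly supported and continuous almost everywhere. The number of $A\in M_N$ of slope $b$ with $A/\sqrt N\in U$ is $F(H_Nu^b)$. By Theorem \ref{hecke} the numerator is asymptotic to $\pi(N)\int F\,d\mu_G$. By the term $d=1$ of Proposition \ref{linear} the denominator is asymptotic to $N\int F\,d\mu_G$.
\end{proof}

\end{document}
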